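\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{rema}[prop]{Remark}
\newtheorem{nota}[prop]{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[Campana points on hyperplane arrangements]{Campana points on hyperplane arrangements beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50; 11G35; 11P55; 14G05}
\keywords{Campana points; squareful numbers; Gowers norms}

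\begin{abstract}
We count Campana points on $\PP^n$ over $\Q$ whose boundary consists of $n+1+R$ hyperplanes in general position, where $R\geq2$. We obtain an asymptotic formula with the exponents of the log Manin conjecture as soon as $(4-\theta)R$ of the hyperplanes have multiplicity two, for an absolute constant $\theta>0$. The square-root barrier for this problem lies at $4R$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Manin's conjecture \cite{FMT} predicts that a Fano variety has about $cT^a(\log T)^{b-1}$ rational points of height at most $T$ outside an exceptional set, with $a$ and $b$ determined by geometry. Varieties with a dense group orbit are the best understood case. For the unipotent groups of Shalika and Tschinkel \cite{ST}, and for solvable and semisimple groups, see the recent work of Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT}.

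Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite{PSTVA} extended the conjecture to Campana points and proved it for vector groups. Xiao \cite{Xiao} then treated the Heisenberg group, Pieropan and Schindler \cite{PS} split toric varieties, and Chow, Loughran, Takloo-Bighash and Tanimoto \cite{CLTT} wonderful compactifications. In all of these works the boundary is invariant under a group with a dense orbit. The conjecture itself assumes no symmetry.

The basic examples without symmetry are given by $n+1+R$ hyperplanes in $\PP^n$ with $R\geq1$. Their Campana points are the solutions of $R$ linear equations in powerful numbers. For $R=1$ and squareful numbers, Van Valckenborgh \cite{VV} treated five or more variables and Shute \cite{Sh1} four; see \cite{BVV} for three variables. Browning and Yamagishi \cite{BY} allowed arbitrary multiplicities when there are many variables.

For $R$ equations in $s$ squareful numbers of size at most $T$, there are about $T^{s/2}$ choices of the variables and one expects about $T^{s/2-R}$ solutions. The second number exceeds the square root of the first only if $s>4R$. So even square-root cancellation in every exponential sum does not give an asymptotic formula for $s\leq4R$. The same barrier occurs for systems of $R$ quadratic forms, where Kim and Yeon \cite{KY} recently reached $4R+1$ variables.

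In this paper we prove the asymptotic formula on the barrier for every $R\geq2$, and a positive proportion below it when $R$ is large. We first fix the terminology of \cite{PSTVA} in the case that we need.

\subsection{Campana orbifolds}
Let $\ell_1,\dots,\ell_s\in\Z[v_0,\dots,v_n]$ be primitive linear forms, any $n+1$ of which are linearly independent, and write $s=n+1+R$. Let $D_i\subset X=\PP^n$ be the hyperplane $\ell_i=0$. Choose multiplicities $m_i\in\Z_{\geq2}\cup\{\infty\}$ and put
\begin{equation*}
D_\varepsilon=\sum_{i=1}^s\Bigl(1-\frac1{m_i}\Bigr)D_i .
\end{equation*}
Then $(X,D_\varepsilon)$ is a dlt Campana orbifold, and it is klt if all $m_i$ are finite. We use the integral model $\PP^n_\Z$.

\subsection{Campana points}
Represent a point of $X(\Q_p)$ by a primitive vector $\mathbf v\in\Z_p^{n+1}$. It is a \emph{local Campana point} if, for each $i$, either $\ell_i(\mathbf v)$ is a unit, or $m_i<\infty$ and $p^{m_i}\mid\ell_i(\mathbf v)$. A rational point is a \emph{Campana point} if it is a local Campana point at every prime.

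A nonzero integer is \emph{$m$-full} if each of its prime factors occurs with exponent at least $m$. The $2$-full integers are called \emph{squareful}, and the $\infty$-full integers are $\pm1$. Thus a primitive $\mathbf v\in\Z^{n+1}$ gives a Campana point off the boundary exactly when every $\ell_i(\mathbf v)$ is $m_i$-full. We denote by $\mathsf N(T)$ the number of Campana points off the boundary with
\begin{equation*}
\mathsf H(\mathbf v):=\max_i|\ell_i(\mathbf v)|\leq T .
\end{equation*}

\subsection{A log Manin conjecture}
The divisor $-(K_X+D_\varepsilon)$ has degree
\begin{equation*}
a=\sum_{i=1}^s\frac1{m_i}-R ,
\end{equation*}
and $\mathrm{Pic}(X)$ has rank one. The prediction of \cite{PSTVA} therefore has the following form.

\begin{conj}\label{conj}
Suppose that $(X,D_\varepsilon)$ is klt, that $a>0$, and that the Campana points are not thin. After the removal of a thin set, the number of Campana points of height at most $T$ is asymptotic to $cT^a$ with $c>0$.
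\end{conj}

A value for $c$ is also proposed in \cite{PSTVA}. It is not correct in general \cite{Sh2}, see also \cite{CLTT}, and we leave it out of the statement.

\subsection{Main results in this paper}
\begin{theo}\label{main1}
There is an absolute constant $\theta>0$ with the following property. Let $(X,D_\varepsilon)$ be klt, and suppose that
\begin{equation}\label{hyp}
R\geq2,\qquad \#\{i: m_i=2\}\geq(4-\theta)R .
\end{equation}
Then there are $c\geq0$ and $\delta>0$ such that
\begin{equation}\label{asymp}
\mathsf N(T)=cT^a+O(T^{a-\delta}).
\end{equation}
We have $c>0$ if and only if there is a local Campana point at every prime. In that case the Campana points are dense in the product of $X(\R)$ and the sets of local Campana points. In particular Conjecture \ref{conj} holds, with the boundary as exceptional set.
\end{theo}

The constant is given in \eqref{const}. By \cite[Theorem 1.1]{NS}, the density statement implies that the Campana points are not thin when $c>0$.

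\begin{theo}\label{main2}
Let $(X,D_\varepsilon)$ be dlt and satisfy \eqref{hyp}. Then \eqref{asymp} holds, and $c>0$ if and only if there is a Campana point off the boundary.
\end{theo}

\begin{rema}
If more than $4R$ multiplicities equal $2$, the asymptotic formula follows from H\"older's inequality and a fourth moment bound. Our contribution is the remaining range. Its first case is $\PP^5$ with eight hyperplanes of multiplicity two, where $a=2$. We do not reach the whole log Fano range, which is $s>2R$ when all $m_i=2$. The constant $\theta$ is small and we have not computed it. The method does not apply to $R=1$.
\end{rema}

For the proofs, we write the number of solutions as an integral over $(\R/\Z)^R$ and decompose it as
\begin{equation*}
\mathsf I=\mathsf I_0+\mathsf I_1+\mathsf I_2 .
\end{equation*}
Here $\mathsf I_0$ comes from the major arcs and gives the main term.

The integral $\mathsf I_1$ is taken over the minor arc points at which many exponential sums exceed square-root size. The difficulty specific to Campana points appears here. A squareful number is $x^2y^3$, and for $x$ and $y$ of similar size the elementary fourth moment bounds are no better than the bound for the squares. We show that the \emph{popular} differences of such numbers nevertheless carry little energy (Lemma \ref{energy}). For $R\geq2$ this is enough to improve on H\"older's inequality. Sorting differences by popularity is familiar from the theory of higher energies \cite{SS}.

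On the rest of the minor arcs, which gives $\mathsf I_2$, we need cancellation in the integral. We control it by Gowers norms, as in \cite{GT1}, but for $\lfloor R/2\rfloor$ variables at once, so that the saving grows linearly with $R$. To bound the Gowers norms we view theta sums as functions on a closed horocycle, as in \cite{Mar}, and combine differencing with mixing in the manner of Venkatesh \cite{Ven}.

\section{Geometry of hyperplane arrangements}
In this section we pass from the arrangement to a linear system and derive two inequalities from general position.

\begin{nota}
We write $\T=\R/\Z$, $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. For a function $\varphi$ on $\T$, the norm $\|\widehat\varphi\|_q$ is the $\ell^q$ norm of its Fourier coefficients. The letter $\epsilon$ is an arbitrarily small positive number. Implied constants may depend on $\epsilon$ and on the orbifold. We assume $R\geq2$ and put
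\begin{equation*}
u=\lfloor R/2\rfloor\geq R/3 .
\end{equation*}
\end{nota}

Let $A$ be an integral $R\times s$ matrix whose kernel in $\Q^s$ is the image of $\ell=(\ell_1,\dots,\ell_s)$. Denote its columns by $\mathbf a_i$ and put $L_i(\alpha)=\mathbf a_i\cdot\alpha$.

\begin{prop}\label{geom}
\begin{enumerate}
\item Any $R$ columns of $A$ are linearly independent.
\item There is $Q_0\geq1$ such that a vector $\mathbf z\in\Z^s\cap\ker A$ equals $\ell(\mathbf v)$ with $\mathbf v\in\Z^{n+1}$ primitive if and only if $\mathbf z$ lies in certain classes modulo $Q_0^2$ and no prime $p\nmid Q_0$ divides $\mathbf z$.
\end{enumerate}
\end{prop}
\begin{proof}
A vector of $\ker A$ supported on $R$ coordinates has $n+1$ vanishing coordinates, so it is zero. This is (1). For (2), let $Q_0$ be the index of $\Lambda=\ell(\Z^{n+1})$ in $\Lambda'=\Z^s\cap\ker A$. If $p\nmid Q_0$, then $p\mid\mathbf v$ is equivalent to $p\mid\ell(\mathbf v)$. If $p\mid Q_0$, then $\Lambda\supset p\Lambda\supset Q_0^2\Lambda'$.
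\end{proof}

By (1), any $R$ of the $L_i(\alpha)$ are independent and uniformly distributed on $\T$ when $\alpha$ is uniformly distributed on $\T^R$. In the next two lemmas all functions on $\T$ are bounded and measurable, and $I\subset\{1,\dots,s\}$.

\begin{lemm}\label{holder}
Let $\omega_i\in[0,1]$ satisfy $\sum_{i\in I}\omega_i=R$. Then
\begin{equation*}
\Bigl|\int_{\T^R}\prod_{i\in I}\varphi_i(L_i\alpha)\dd\alpha\Bigr|\leq\prod_{i\in I}\|\widehat\varphi_i\|_{1/(1-\omega_i)} .
\end{equation*}
\end{lemm}
\begin{proof}
Passing to Fej\'er means, we may assume that the $\varphi_i$ are trigonometric polynomials. The integral is then the sum of $\prod\widehat\varphi_i(k_i)$ over the solutions of $\sum k_i\mathbf a_i=0$. A solution is determined by any $|I|-R$ of its coordinates. The vector $(1-\omega_i)$ is a convex combination of indicator vectors of subsets of $I$ of that size, so H\"older's inequality gives the claim.
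\end{proof}

Put $\Delta_h\varphi(\beta)=\varphi(\beta+h)\overline{\varphi(\beta)}$. The Gowers norms are defined by
\begin{equation*}
\|\varphi\|_{U^k}^{2^k}=\int_{\T^{k+1}}\Delta_{h_1}\cdots\Delta_{h_k}\varphi(\beta)\dd\beta\dd h_1\cdots\mathrm dh_k .
\end{equation*}
These norms and the $L^p$ norms are unchanged by translation and by dilation by a nonzero integer.

\begin{lemm}\label{neumann}
Let $|I|\leq4R$, and let $J\subset I$ have $u$ elements. Suppose that $\varphi_i=U_i+V_i$ for $i\in J$. Then for every $\mathbf k\in\Z^R$,
\begin{equation*}
\Bigl|\int_{\T^R}e(\mathbf k\cdot\alpha)\prod_{i\in I}\varphi_i(L_i\alpha)\dd\alpha\Bigr|
\leq\prod_{i\in I\setminus J}\|\varphi_i\|_\infty\prod_{i\in J}\bigl(\|U_i\|_{U^8}+\|V_i\|_1\bigr).
\end{equation*}
\end{lemm}
\begin{proof}
Expand the product over $J$, and consider the term with $U_i$ for $i\in J'$ and $V_i$ for $i\in J\setminus J'$. Split $I\setminus J$ into eight possibly empty classes $I_1,\dots,I_8$, each of size at most $R-u$. The forms indexed by $I_j\cup J$ are linearly independent. So for $i\in J'$ there is $\mathbf w_{ij}\in\Z^R$ on which $L_i$ is nonzero and all the other forms indexed by $I_j\cup J$ vanish.

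Replace $\alpha$ by $\alpha+\sum_{i,j}h_{ij}\mathbf w_{ij}$ and average over $\mathbf h_j=(h_{ij})_i\in\T^{J'}$ for $1\leq j\leq8$. The factors $V_i$ do not change. The factors indexed by $I_j$ do not depend on $\mathbf h_j$. The character is the product of a factor independent of $\mathbf h_1$ and a factor independent of $\mathbf h_2$.

Fix $\alpha$ and apply the Cauchy--Schwarz inequality once for each $\mathbf h_j$, as in \cite[Appendix B]{GT1}. The average is then at most $\prod_{I\setminus J}\|\varphi_i\|_\infty\prod_{J\setminus J'}|V_i(L_i\alpha)|$ times the box norm of
\begin{equation*}
(\mathbf h_1,\dots,\mathbf h_8)\longmapsto\prod_{i\in J'}U_i\Bigl(L_i\alpha+\sum_jL_i(\mathbf w_{ij})h_{ij}\Bigr).
\end{equation*}
This box norm equals $\prod_{J'}\|U_i\|_{U^8}$. Integration over $\alpha$ gives the factor $\prod_{J\setminus J'}\|V_i\|_1$.
\end{proof}

\section{Squareful sums and theta functions}
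In this section we study a single exponential sum. All exponents denoted by $c$, $c_j$ or $C$ in this section are positive absolute constants.

\begin{defi}
Let $N\geq2$. A \emph{squareful sum of length $N$} is a function
\begin{equation*}
f(\beta)=\sum_{y\in\mathcal Y}\ \sum_{\substack{x\geq1\\ w|y|^3x^2\leq N'}}e\bigl((\beta+\gamma)wy^3x^2\bigr),
\end{equation*}
where $0<N'\leq N$, $w$ is a positive integer, $\gamma\in\Q$, and $\mathcal Y$ is a set of squarefree integers of either sign. Its \emph{level} is the denominator of $\gamma$.
\end{defi}

Our estimates are uniform in these data. The integers $wy^3x^2$ are distinct, we have $f\ll N^{1/2}$, and
\begin{equation}\label{tail}
\#\{(x,y): w|y|^3x^2\leq N,\ w|y|^3>E\}\ll N^{1/2}E^{-1/6}\qquad(E\geq1).
\end{equation}

\subsection{Differences of squareful numbers}
\begin{lemm}\label{energy}
Let $P\geq1$ and let $Y$ be a positive integer with $P^2Y^3\leq N$. Let $\mathcal Z$ be a set of integers $x^2y^3$ with $1\leq x\leq P$, $Y\leq|y|<2Y$ and $y$ squarefree. Put $r(k)=\#\{z\in\mathcal Z:z+k\in\mathcal Z\}$. Then
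\begin{equation}\label{E1}
\sum_kr(k)^2\ll N^\epsilon P^2Y^2\min(P,Y).
\end{equation}
If $P\geq Y^{3/4}$, then moreover
\begin{equation}\label{E2}
\sum_{k:\ r(k)\geq4Y}r(k)^2\ll N^{1+\epsilon}Y^{-1/4}.
\end{equation}
\end{lemm}
\begin{proof}
Sort the elements counted by $r(k)$ according to $y$, which takes at most $2Y$ values. If $r(k)\geq4Y$, there are at least $r(k)^2/(2Y)-r(k)\geq r(k)^2/(4Y)$ ordered pairs $z\neq z'$ among them with the same $y$. For such a pair put $z_1=z+k$ and $z_2=z'+k$. Then
\begin{equation*}
z_1-z_2=y^3(x^2-x'^2)\neq0 ,
\end{equation*}
so $(z_1,z_2)$ determines $(z,z',k)$ up to $O(N^\epsilon)$ choices. Hence
\begin{equation}\label{E3}
\sum_{k:\ r(k)\geq4Y}r(k)^2\ll N^\epsilon YS,
\end{equation}
where $S$ counts the pairs $z_1\neq z_2$ in $\mathcal Z$ such that $y^3\mid z_1-z_2$ for some squarefree $y\in[Y,2Y)$. Both $S$ and $\sum_kr(k)$ are at most $|\mathcal Z|^2\ll P^2Y^2$. This gives \eqref{E1} with $Y$ in place of the minimum. Sorting according to $x$, and factoring $x^2(y^3-y'^3)$, gives it with $P$.

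For \eqref{E2} we improve the bound for $S$. Write $z_j=x_j^2y_j^3$ and $D=Y^{1/4}$. By the divisor bound, there are $O(N^\epsilon P^2Y^2/D)$ pairs with $\gcd(x_1y_1,x_2y_2)>D$.

Consider the other pairs. A prime factor of $y$ divides both $z_1,z_2$ or neither. So $q=y/\gcd(y,x_1y_1)$ is coprime to $z_1z_2$ and lies in $[Y/D,2Y)$. Fix $y_1,y_2,q$ and $d=\gcd(x_1,x_2)\leq D$, in $O(DY^3)$ ways. The congruence $x_1^2y_1^3\equiv x_2^2y_2^3\pmod{q^3}$ puts the coprime pair $(x_1,x_2)/d$ in one of $O(N^\epsilon)$ lattices of index $q^3$. Each lattice contains $O(1+P^2/q^3)$ coprime pairs in $[1,P]^2$, because the angle between two of them is $\gg q^3/P^2$. Therefore
\begin{equation*}
S\ll N^\epsilon\bigl(P^2Y^2/D+DY^3+D^4P^2\bigr)\ll N^\epsilon P^2Y^{7/4},
\end{equation*}
and \eqref{E2} follows from \eqref{E3}.
\end{proof}

Decomposing $f$ dyadically in $|y|$ and using \eqref{E1}, we obtain for every squareful sum
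\begin{equation}\label{L4}
\int_\T|f(\beta)|^4\dd\beta\ll N^{1+\epsilon}.
\end{equation}

\subsection{Large values}
We use two standard facts \cite[Lemmas 4.4 and 4.5]{GT2}, valid for $K\geq2$.
\begin{enumerate}
\item[(W1)] If $P\geq1$ and $|\sum_{x\leq P}e(\beta x^2)|\geq P/K$, then $\|q\beta\|\ll K^C/P^2$ for some positive integer $q\ll K^C$.
\item[(W2)] Let $Y\geq K^C$ and $\rho\leq1/(4K)$. If $\|\beta y^3\|\leq\rho$ for at least $Y/K$ positive integers $y\leq Y$, then $\|q\beta\|\ll\rho K^C/Y^3$ for some positive integer $q\ll K^C$.
\end{enumerate}

\begin{lemm}\label{weyl}
If $|f(\beta)|\geq N^{1/2}/K$ with $K\geq2$, then $\|q(\beta+\gamma)\|\ll K^C/N$ for some positive integer $q\ll K^C$.
\end{lemm}
\begin{proof}
By \eqref{tail} there is a $y$ with $w|y|^3\ll K^6$ for which the sum over $x$ is $\gg N^{1/2}/K^3$. Its length is then $\gg N^{1/2}/K^3$ and at most $N^{1/2}$. Apply (W1).
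\end{proof}

By \eqref{L4}, the set where $|f|\geq MN^{1/4}$ has measure $O(N^\epsilon M^{-4})$. The next lemma improves on this in a form suited to Lemma \ref{holder}.

\begin{lemm}\label{majorant}
There is an absolute constant $\eta>0$ with the following property. Let $1\leq M\leq N^{1/4}$ and $G=\min(M,N^{1/4}/M)$. The indicator function of $\{|f|\geq MN^{1/4}\}$ is at most a sum of $O(\log N)$ bounded real functions $\Phi$, each of which satisfies
\begin{equation}\label{gain}
\|\widehat\Phi\|_{1/(1-\omega)}\ll N^\epsilon G^{-\eta}M^{-4\omega}
\end{equation}
for some $\omega\in\{0,\frac12,1\}$.
\end{lemm}
\begin{proof}
After a translation and a dilation we may assume $\gamma=0$ and $w=1$. If $M\ll\log N$ we take $\Phi=1$. Otherwise we decompose $f$ dyadically and absorb logarithms in $N^\epsilon$. It then suffices to treat
\begin{equation*}
\mathcal E=\{|f_Y|\geq MN^{1/4}\},
\end{equation*}
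where $f_Y=\sum_y\vartheta_y$ is the part of $f$ with $Y\leq|y|<2Y$ and $\vartheta_y$ is the sum over $x$. Put $P=(N'/Y^3)^{1/2}$, which we may assume to be at least $1$. There are three cases.

(1) Suppose $Y<G$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\mathbf 1_{\mathcal E}\leq\frac{2Y}{M^2N^{1/2}}\sum_y|\vartheta_y|^2 .
\end{equation*}
The constant term on the right is $\ll Y^{1/2}/M^2\leq G^{-1}$, so it satisfies \eqref{gain} with $\omega=0$. By the divisor bound, every other Fourier coefficient is
\begin{equation*}
\ll N^\epsilon Y/(M^2N^{1/2})\leq N^\epsilon G^{-1}M^{-4}.
\end{equation*}
So the nonconstant part satisfies \eqref{gain} with $\omega=1$.

(2) Suppose $Y\geq G$ and $P<Y^{3/4}$. By \eqref{E1}, the measure of $\mathcal E$ is $O(N^\epsilon Y^{-1/4}M^{-4})$. Take $\Phi=\mathbf 1_{\mathcal E}$ and $\omega=1$.

(3) Suppose $Y\geq G$ and $P\geq Y^{3/4}$. We may assume that $Y$ is large, since otherwise $\Phi=1$ will do. Put $K=4PY/(MN^{1/4})$. We have $K\geq2$ unless $\mathcal E$ is empty. Let $c$ be a small constant.

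If $K\geq Y^c$, use the majorant $|f_Y|^2/(M^2N^{1/2})$, whose Fourier coefficients are $r(k)/(M^2N^{1/2})$. By \eqref{E2}, the coefficients with $r(k)\geq4Y$ have $\ell^2$ norm $O(N^\epsilon Y^{-1/8}M^{-2})$. This is \eqref{gain} with $\omega=\frac12$. Each remaining coefficient is
\begin{equation*}
\ll\frac{Y}{M^2N^{1/2}}\ll\frac{P^2Y^3}{NK^2M^4}\leq Y^{-2c}M^{-4},
\end{equation*}
which is \eqref{gain} with $\omega=1$.

If $K<Y^c$ and $\beta\in\mathcal E$, then $|\vartheta_y(\beta)|\gg P/K$ for $\gg Y/K$ values of $y$. By (W1) and the pigeonhole principle, there is a single $q\ll K^C$ with $\|q\beta y^3\|\ll K^C/P^2$ for $\gg Y/K^C$ of them. If $c$ is small enough, (W2) applies and gives $\|q'\beta\|\ll K^C/(P^2Y^3)$ with $q'\ll K^C$. Since $M^{-4}\gg1/(P^2Y)$, the measure of $\mathcal E$ is
\begin{equation*}
\ll K^C/(P^2Y^3)\ll K^CY^{-2}M^{-4}\ll Y^{-1}M^{-4}.
\end{equation*}
Take $\Phi=\mathbf 1_{\mathcal E}$ and $\omega=1$.
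\end{proof}

\subsection{Theta functions on closed horocycles}
Let $\mathcal M=\Gamma(2)\backslash\mathrm{SL}_2(\R)$, with its invariant probability measure. For $P\geq1$ put
\begin{equation*}
\mathrm n(h)=\begin{pmatrix}1&2h\\0&1\end{pmatrix},\qquad
g_\beta=\mathrm n(\beta)\begin{pmatrix}P^{-1}&0\\0&P\end{pmatrix}.
\end{equation*}
Then $g_{\beta+h/P^2}=g_\beta\mathrm n(h)$. For $\Psi\in C_c^\infty(\mathcal M)$ define a function on $\T$ by $\Psi^*(\beta)=\Psi(g_\beta)$. Let $\mathcal S(\Psi)$ be the maximum of the sup norms of the left invariant derivatives of $\Psi$ up to a sufficiently large fixed order. The horocycle flow mixes, and long closed horocycles equidistribute, at polynomial rates:
\begin{align}
\int_{\mathcal M}\Psi(g\mathrm n(h))\overline{\Psi(g)}\dd g&=\Bigl|\int_{\mathcal M}\Psi\Bigr|^2+O\bigl((1+|h|)^{-c}\mathcal S(\Psi)^2\bigr),\label{mix}\\
\int_\T\Psi^*(\beta)\dd\beta&=\int_{\mathcal M}\Psi+O\bigl(P^{-c}\mathcal S(\Psi)\bigr).\label{equi}
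\end{align}
See \cite{Rat} for \eqref{mix}, \cite{Sar,FF} for \eqref{equi}, and also \cite[\S9]{Ven}.

We shall use the following inequality. For bounded $\varphi$ on $\T$ and any $H>0$,
\begin{equation}\label{vdc}
\|\varphi\|_{U^{k+1}}^{2^{k+1}}\leq\frac1{H^2}\int_0^H\!\!\int_0^H\bigl\|\Delta_{(h-h')/P^2}\varphi\bigr\|_{U^k}^{2^k}\dd h\dd h' .
\end{equation}
Indeed, the left side is the mean over $t_1,\dots,t_k$ of $|\int\Delta_{t_1}\cdots\Delta_{t_k}\varphi|^2$. Replace the integrand by the average of its translates by $h/P^2$ and apply the Cauchy--Schwarz inequality.

\begin{lemm}\label{horo}
For $1\leq k\leq8$ we have $\|\Psi^*\|_{U^k}\leq|\int_{\mathcal M}\Psi|+O(P^{-c_k}\mathcal S(\Psi))$.
\end{lemm}
\begin{proof}
For $k=1$ this is \eqref{equi}. In general $\Delta_{h/P^2}\Psi^*=\Psi_h^*$, where $\Psi_h(g)=\Psi(g\mathrm n(h))\overline{\Psi(g)}$ satisfies $\mathcal S(\Psi_h)\ll(1+|h|)^C\mathcal S(\Psi)^2$. Insert the case $k$ and \eqref{mix} into \eqref{vdc}. Minkowski's inequality gives, for $H\geq1$,
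\begin{equation*}
\|\Psi^*\|_{U^{k+1}}^2\leq\Bigl|\int_{\mathcal M}\Psi\Bigr|^2+O\bigl((H^{-c}+H^CP^{-c_k})\mathcal S(\Psi)^2\bigr).
\end{equation*}
Take $H$ to be a small power of $P$.
\end{proof}

\begin{prop}\label{decomp}
There is an absolute constant $c_0\in(0,\frac14]$ such that every squareful sum of length $N$ has a decomposition $N^{-1/4}f=U+V$ into bounded functions with
\begin{equation*}
\|U\|_{U^8}+\|V\|_1\ll N^{-c_0}.
\end{equation*}
\end{prop}
\begin{proof}
We first decompose $P^{-1/2}\sum_{1\leq x\leq P}e(\beta x^2)$ with a saving $P^{-c}$, for large $P$. Let $H$ be a small power of $P$. Choose an even smooth function $\phi$ with $0\leq\phi\leq1$, equal to $1$ on $[-1,1]$, supported in $|t|\leq1+1/H$, and with $\phi^{(j)}\ll_jH^j$. Put
\begin{equation*}
\vartheta(\beta)=P^{-1/2}\sum_{x\in\Z}\phi(x/P)e(\beta x^2).
\end{equation*}
Our sum differs from $\vartheta/2$ by $O(H^{-1/2})$ in $L^2$, so it suffices to decompose $\vartheta$.

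In $\Delta_{h/P^2}\vartheta$, fix the difference $j$ of the two variables and apply Poisson summation to the remaining one. This gives
\begin{equation*}
\Delta_{h/P^2}\vartheta(\beta)=\Theta_h(g_\beta),\qquad
\Theta_h(g)=\sum_{(j,l)\in\Z^2}(-1)^{jl}W_h\bigl((j,l)g\bigr),
\end{equation*}
where
\begin{equation*}
W_h(\xi,\zeta)=\int_\R\phi(t+\xi/2)\phi(t-\xi/2)\,e\bigl(h(t+\xi/2)^2+t\zeta\bigr)\dd t .
\end{equation*}
Thus $\Theta_h$ is a smooth function on $\mathcal M$. For $|h|\leq H$, each Schwartz seminorm of $W_h$ is bounded by a power of $H$.

Let $\lambda_1(g)$ be the length of a shortest nonzero vector of $\Z^2g$. Fix a smooth $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and put $\psi(g)=\chi(H\lambda_1(g))$. Then $\psi\in C_c^\infty(\mathcal M)$, since a shortest vector of length less than $1$ is unique up to sign. If $\psi(g_\beta)\neq1$, then $\|2j\beta\|\leq2/(PH)$ for some $1\leq j\leq2P/H$. These $\beta$ have measure $O(H^{-2})$. Since $\|\vartheta\|_4\ll P^\epsilon$, the function $U=\vartheta\psi^*$ satisfies
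\begin{equation}\label{trunc}
\|\vartheta-U\|_2\ll P^\epsilon H^{-1/2}.
\end{equation}

For $|h|\leq H$ we have $\Delta_{h/P^2}U=\Psi_h^*$, where $\Psi_h(g)=\Theta_h(g)\psi(g\mathrm n(h))\psi(g)$. As $\lambda_1\geq1/H$ on its support, $\mathcal S(\Psi_h)\ll H^C$. By orthogonality and \eqref{trunc},
\begin{align*}
\int_\T\Psi_h^*&=\frac1P\sum_x\phi(x/P)^2e(hx^2/P^2)+O(P^\epsilon H^{-1/2})\\
&\ll(1+|h|)^{-1/2}+P^\epsilon H^{-1/2}.
\end{align*}
By \eqref{equi}, the same bound holds for $\int_{\mathcal M}\Psi_h$ up to $O(H^CP^{-c})$. Lemma \ref{horo} with $k=7$ and \eqref{vdc} now give
\begin{equation*}
\|U\|_{U^8}^2\ll P^\epsilon H^{-c}+H^CP^{-c}.
\end{equation*}
Together with \eqref{trunc}, this is the required decomposition if $H$ is a small enough power of $P$.

Now let $f$ be a squareful sum. By \eqref{tail} and Parseval's identity, the terms of $N^{-1/4}f$ with $w|y|^3>E$ have $L^2$ norm $O(E^{-1/12})$. We put them into $V$. Each of the other $O(E)$ values of $y$ contributes a translate and dilate of $N^{-1/4}\sum_{x\leq P}e(\beta x^2)$ with $P\leq N^{1/2}$. By the first part this has a decomposition of size $O(N^{-1/4}P^{1/2-c})=O(N^{-c/2})$. Take $E$ to be a small power of $N$.
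\end{proof}

\begin{nota}\label{constants}
With $\eta$ and $c_0$ as above, we define the absolute constants
\begin{equation*}
\tau=\frac{c_0}{48},\qquad\lambda=\frac{c_0}3,\qquad\theta=\min\Bigl(\frac{\tau\eta}9,\frac{\tau\lambda}2\Bigr).
\end{equation*}
Put $\sigma=\lceil(4-\theta)R\rceil$ and $\kappa=R-\sigma/4$. Then
\begin{equation*}
3R+2\leq\sigma\leq4R,\qquad0\leq4\kappa\leq\theta R .
\end{equation*}
From now on we assume \eqref{hyp}, and number the hyperplanes so that $m_1=\dots=m_\sigma=2$. Given $0<\delta\leq1/100$, the major arcs $\mathfrak M\subset\T^R$ consist of the points $\alpha+\beta/N$, where $\alpha\in(\Q/\Z)^R$ has order at most $N^\delta$ and $\beta\in\R^R$ satisfies $|\beta|\leq N^\delta$. Their complement is denoted by $\mathfrak m$.
\end{nota}

\section{Counting integrals I}\label{sec1}
In this section we evaluate the integral over the major arcs, with $N=T$.

For finite $m$, every $m$-full integer is uniquely $bx^m$, where $x\geq1$ and $b$ lies in
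\begin{equation*}
\mathcal B_m=\{\pm y_1^{m+1}\cdots y_{m-1}^{2m-1}: y_j\geq1,\ y_1\cdots y_{m-1}\text{ squarefree}\}.
\end{equation*}
The set $\mathcal B_m$ has $O(T^{1/(m+1)})$ elements of size at most $T$. Let $\nu_{m,b}$ be the image of the uniform probability measure on $\widehat\Z\times[0,1]$ under
\begin{equation*}
(x,t)\longmapsto(bx^m,\mathrm{sgn}(b)t^m)\in\widehat\Z\times\R .
\end{equation*}
For $m=\infty$, put $\mathcal B_\infty=\{\pm1\}$, omit the variable $x$, and let $\nu_{\infty,b}$ be the unit mass at $(b,0)$.

Fix subsets $\mathcal B_i'\subset\mathcal B_{m_i}$, intervals $\mathcal J_i\subset[-1,1]$, a modulus $Q$ and a class $\mathbf z^0$ modulo $Q$. We require $\mathcal J_i=[-1,1]$ if $m_i=\infty$. Implied constants may depend on these data. For squarefree $d$ coprime to $Q$, let $\mathcal Z_i$ be the set of $m_i$-full integers $z=bx^{m_i}$ such that
\begin{equation*}
b\in\mathcal B_i',\qquad z/T\in\mathcal J_i,\qquad z\equiv z_i^0\pmod Q,\qquad d\mid z .
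\end{equation*}
With $S_i(\beta)=\sum_{z\in\mathcal Z_i}e(\beta z)$, we have
\begin{equation}\label{Nd}
\mathsf N_d(T):=\#\Bigl\{\mathbf z\in\prod_i\mathcal Z_i:A\mathbf z=0\Bigr\}=\int_{\T^R}\prod_{i=1}^sS_i(L_i\alpha)\dd\alpha .
\end{equation}
Let $\mathsf I_0$ be the part of this integral over $\mathfrak M$.

Let $\nu_i$ be the finite measure $\sum_{b\in\mathcal B_i'}|b|^{-1/m_i}\nu_{m_i,b}$, restricted to the pairs $(z,t)$ with $z\equiv z_i^0\pmod Q$, $d\mid z$ and $t\in\mathcal J_i$. For $\alpha\in\Q/\Z$ and $\beta\in\R$ put $\widehat\nu_i(\alpha,\beta)=\int e(\alpha z+\beta t)\dd\nu_i$.

\begin{prop}\label{major}
The expression
\begin{equation*}
\mathfrak c_d=\sum_{\alpha\in(\Q/\Z)^R}\int_{\R^R}\prod_{i=1}^s\widehat\nu_i(L_i\alpha,L_i\beta)\dd\beta
\end{equation*}
converges absolutely. If $\delta$ is small enough in terms of the orbifold, then
\begin{equation*}
\mathsf I_0=\mathfrak c_dT^a+O(d^{s}T^{a-\delta/3}).
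\end{equation*}
\end{prop}
\begin{proof}
Let $\alpha\in\Q/\Z$ have order $q$. For each $b$, split $x$ into classes modulo $qdQ$ and compare the sum with an integral. For finite $m_i$ this gives
\begin{equation*}
S_i(\alpha+\beta/T)=T^{1/m_i}\widehat\nu_i(\alpha,\beta)+O\bigl(qd(1+|\beta|)T^{1/(m_i+1)}\bigr).
\end{equation*}
For $m_i=\infty$ the error is $O(|\beta|/T)$. Also $S_i\ll T^{1/m_i}$, and $\mathfrak M$ has measure $O(T^{-R+(2R+1)\delta})$. For small $\delta$ we obtain the stated formula, with $\mathfrak c_d$ truncated to orders at most $T^\delta$ and to $|\beta|\leq T^\delta$.

It remains to bound the tails. Let $i\leq\sigma$. Detect the congruences modulo $dQ$ by additive characters and use the bound for quadratic Gauss sums. Since $\sum_y|y|^{-3/2}\gcd(q,y^3)^{1/2}\ll q^\epsilon$, we find
\begin{equation*}
\widehat\nu_i(\alpha,\beta)\ll d^{1/2}q^{-1/2+\epsilon}(1+|\beta|)^{-1/2}.
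\end{equation*}

Now let $\alpha\in(\Q/\Z)^R$ have order $q$, and let $q_i$ be the order of $L_i\alpha$. Let $\Delta_A\neq0$ be the product of the $R\times R$ minors of $A$. For each prime $p$, at most $R-1$ indices satisfy $v_p(q_i)<v_p(q)-v_p(\Delta_A)$. Hence $q_1\cdots q_\sigma\gg q^{\sigma-R+1}$. In the same way $|L_i\beta|\gg|\beta|$ for all but $R-1$ indices. As $\sigma-R+1\geq2R+3$, the integrand in $\mathfrak c_d$ is
\begin{equation*}
\ll d^sq^{-R-3/2+\epsilon}(1+|\beta|)^{-R-3/2}.
\end{equation*}
There are at most $q^R$ points of order $q$, and the proposition follows.
\end{proof}

\section{Counting integrals II}
In this section and the next, $f_1,\dots,f_\sigma$ are arbitrary squareful sums of length $N$, $F_i=N^{-1/4}f_i$, and $\mathbf k\in\Z^R$. Let
\begin{equation*}
\Omega=\bigl\{\alpha\in\T^R: |F_i(L_i\alpha)|>N^\tau\text{ for at least }\lambda R\text{ indices }i\text{ with }u<i\leq\sigma\bigr\}.
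\end{equation*}
Note that $F_1,\dots,F_u$ do not enter this definition. We put
\begin{equation*}
\mathsf I_1=\int_{\mathfrak m\cap\Omega}e(\mathbf k\cdot\alpha)\prod_{i=1}^\sigma F_i(L_i\alpha)\dd\alpha ,
\end{equation*}
and let $\mathsf I_2$ be the same integral over $\mathfrak m\setminus\Omega$. In this normalization the expected main term has size $N^{-\kappa}$.

\begin{lemm}\label{measure}
Let $1\leq M\leq N^{1/4}$ and $G=\min(M,N^{1/4}/M)$. For any $R+u$ indices $i\leq\sigma$, the set of $\alpha$ with $|F_i(L_i\alpha)|\geq M$ for all of them has measure $O(N^\epsilon M^{-4R}G^{-\eta u})$.
\end{lemm}
\begin{proof}
Let $\mathcal E_i=\{|F_i|\geq M\}$. For $u$ of the indices, replace $\mathbf 1_{\mathcal E_i}$ by the majorant of Lemma \ref{majorant}, and expand the product. In a given term, the exponents $\omega$ of these $u$ factors have a sum $W\leq R/2$. Give each of the other $R$ indices the exponent $\omega=1-W/R\geq\frac12$. For these, the Hausdorff--Young inequality and \eqref{L4} yield
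\begin{equation*}
\|\widehat{\mathbf 1}_{\mathcal E_i}\|_{1/(1-\omega)}\leq\mathrm{meas}(\mathcal E_i)^\omega\ll N^\epsilon M^{-4\omega}.
\end{equation*}
The exponents add up to $R$. The claim follows from Lemma \ref{holder} and \eqref{gain}.
\end{proof}

\begin{prop}\label{large}
For every $0<\delta\leq1/100$ there is $\delta'>0$ such that $\mathsf I_1\ll N^{-\kappa-\delta'}$ whenever the levels of the $f_i$ are at most $N^{\delta'}$.
\end{prop}
\begin{proof}
We may assume that $N$ is large. Split $\mathfrak m\cap\Omega$ into $O(N^\epsilon)$ pieces on which
\begin{equation*}
M_i\leq\max(1,|F_i(L_i\alpha)|)<2M_i ,
\end{equation*}
where the $M_i$ are powers of two. Fix a nonempty piece, and renumber so that $M_1\geq\dots\geq M_\sigma$. Put
\begin{equation*}
M=M_{R+u},\qquad K=N^{1/4}/M,\qquad\Pi=\prod_{i\leq R+u}M_i/M .
\end{equation*}

We claim that $K\geq N^{\delta_1}$ for some $\delta_1>0$ depending on $\delta$ and $R$, provided that $\delta'\leq\delta_1$. Otherwise Lemma \ref{weyl} gives $\|q_iL_i\alpha\|\ll N^{C\delta_1-1}$ with $q_i\ll N^{C\delta_1}$ for $R$ independent forms $L_i$. For small $\delta_1$ this forces $\alpha\in\mathfrak M$, a contradiction.

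On our piece the integrand is $O(M^\sigma\Pi)$. We have two bounds for its measure. First, independence and \eqref{L4} give
\begin{equation*}
\ll N^\epsilon\prod_{i\leq R}M_i^{-4}\leq N^\epsilon M^{-4R}\Pi^{-2}.
\end{equation*}
Second, Lemma \ref{measure} gives $\ll N^\epsilon M^{-4R}G^{-\eta u}$ with $G=\min(M,K)$; this is trivially true if $M=1$. We take the geometric mean with weights $\frac23$ and $\frac13$. The piece then contributes
\begin{equation}\label{piece}
\ll N^\epsilon M^{-4\kappa}\,\Pi^{-1/3}G^{-\eta R/9}.
\end{equation}

If $M\geq N^{\tau/2}$, then $G\geq K^{2\tau}$. Since $4\kappa\leq\tau\eta R/9$, the bound \eqref{piece} is
\begin{equation*}
\ll N^{-\kappa+\epsilon}K^{4\kappa-2\tau\eta R/9}\leq N^{-\kappa+\epsilon-\delta_1\tau\eta R/9}.
\end{equation*}
If $M<N^{\tau/2}$, we use the definition of $\Omega$. At least $\lambda R$ of the $M_i$ exceed $N^\tau/2$, so $\Pi\gg N^{\tau\lambda R/2}$. Then \eqref{piece} is $O(N^{\epsilon-\tau\lambda R/6})$. This suffices because $\kappa\leq\tau\lambda R/8$.
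\end{proof}

\section{Counting integrals III}
In this section we exhibit cancellation in $\mathsf I_2$ and complete the treatment of the minor arcs.

\begin{prop}\label{small}
We have $\mathsf I_2\ll N^{-c_0R/6}$.
\end{prop}
\begin{proof}
We first integrate over all of $\T^R\setminus\Omega$. Partition this set according to the set $I'$ of indices $i>u$ for which $|F_i(L_i\alpha)|>N^\tau$. By definition $|I'|<\lambda R$. The integral over one part is an integral over the whole of $\T^R$, in which $F_i$ is replaced, for $i>u$, by
\begin{equation*}
\varphi_i=\begin{cases}F_i\mathbf 1_{|F_i|>N^\tau}&\text{if }i\in I',\\ F_i\mathbf 1_{|F_i|\leq N^\tau}&\text{if }i\notin I'.\end{cases}
\end{equation*}
Since $F_i\ll N^{1/4}$, we have
\begin{equation*}
\prod_{i>u}\|\varphi_i\|_\infty\ll N^{\lambda R/4+4\tau R}=N^{c_0R/6}.
\end{equation*}
The functions $F_1,\dots,F_u$ have not been truncated, so Proposition \ref{decomp} applies to each of them. Lemma \ref{neumann} with $J=\{1,\dots,u\}$ bounds the integral by $O(N^{c_0R/6-c_0u})=O(N^{-c_0R/6})$.

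It remains to remove $\mathfrak M\setminus\Omega$. This set has measure $O(N^{-R+3\delta R})$, and the integrand on it is $O(N^{u/4+c_0R/6})$. Its contribution is $O(N^{-R/2})$.
\end{proof}

\begin{coro}\label{minor}
\begin{enumerate}
\item For every $0<\delta\leq1/100$ there is $\delta'>0$ such that, for all $\mathbf k\in\Z^R$ and all squareful sums $f_i$ of length $N$ and level at most $N^{\delta'}$,
\begin{equation*}
\int_{\mathfrak m}e(\mathbf k\cdot\alpha)\prod_{i=1}^\sigma f_i(L_i\alpha)\dd\alpha\ll N^{\sigma/2-R-\delta'}.
\end{equation*}
\item Uniformly in $\mathbf k$ and in positive integers $w_i$, the equation $\sum_{i\leq\sigma}w_iz_i\mathbf a_i=\mathbf k$ has $O(N^{\sigma/2-R+\epsilon})$ solutions in squareful integers $z_i$ with $|w_iz_i|\leq N$.
\end{enumerate}
\end{coro}
\begin{proof}
We have $\kappa<c_0R/6$ and $\sigma/4-\kappa=\sigma/2-R$. So (1) follows from Propositions \ref{large} and \ref{small}. For (2), apply (1) with $\delta$ arbitrarily small and estimate the integral over $\mathfrak M$ trivially.
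\end{proof}

\section{Proof of main results}
We keep the data $\mathcal B_i',\mathcal J_i,Q,\mathbf z^0$ of \S\ref{sec1}. Let $\mathsf N^*(T)$ be the number of vectors counted by $\mathsf N_1(T)$ that are divisible by no prime $p\nmid Q$. The next proposition allows infinite multiplicities.

\begin{prop}\label{count}
We have $\mathfrak c_d\ll d^{-3}$, and for some $\delta>0$,
\begin{equation*}
\mathsf N^*(T)=\mathfrak c^*T^a+O(T^{a-\delta}),\qquad\mathfrak c^*=\sum_{\gcd(d,Q)=1}\mu(d)\mathfrak c_d .
\end{equation*}
\end{prop}
\begin{proof}
In the part of \eqref{Nd} over $\mathfrak m$, fix the variables $z_i$ with $i>\sigma$. There are $O(T^{a+R-\sigma/2})$ choices. For $i\leq\sigma$, detect the congruences by additive characters. Then $S_i$ becomes a linear combination of squareful sums of level at most $dQ$, whose coefficients have bounded $\ell^1$ norm. Corollary \ref{minor}(1) and Proposition \ref{major} give $\delta_0>0$ such that
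\begin{equation}\label{smalld}
\mathsf N_d(T)=\mathfrak c_dT^a+O(d^sT^{a-\delta_0})\qquad(d\leq T^{\delta_0}).
\end{equation}

Next let $d$ be any squarefree integer, and suppose that it divides a squareful number $z=x^2y^3$. Put $w=\gcd(d,y)$. Then $d/w$ divides $x$, so $z=d^2wz'$ with $z'$ squareful. In particular $\mathsf N_d(T)=0$ for $d^2>T$. For $d^2\leq T$, apply Corollary \ref{minor}(2) with $N=2T/d^2$ and sum over the divisors $w_i$ of $d$. Since $\sigma/2-R\geq2$, we get
\begin{equation}\label{larged}
\mathsf N_d(T)\ll T^{a+\epsilon}d^{-4}.
\end{equation}
Comparing \eqref{smalld} and \eqref{larged}, with $T$ a large fixed power of $d$, shows that $\mathfrak c_d\ll d^{-3}$.

Finally, $\mathsf N^*(T)=\sum_{\gcd(d,Q)=1}\mu(d)\mathsf N_d(T)$. Use \eqref{smalld} for $d\leq T^{\delta_0/(s+2)}$ and \eqref{larged} for the other $d$.
\end{proof}

Take $\mathcal B_i'=\mathcal B_{m_i}$, $\mathcal J_i=[-1,1]$ and $Q=Q_0^2$, and let $\mathbf z^0$ run over the classes of Proposition \ref{geom}(2). This proves \eqref{asymp} in both theorems, with
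\begin{equation}\label{const}
c=\frac12\sum_{\mathbf z^0}\ \sum_{\gcd(d,Q_0)=1}\mu(d)\,\mathfrak c_d(\mathbf z^0).
\end{equation}
If $c>0$, there are Campana points off the boundary, and hence local Campana points at every prime. It remains to prove the converse statements and the density.

\subsection{Proof of Theorem \ref{main1}}
Assume that all $m_i$ are finite and that local Campana points exist at every prime. Let $\Sigma$ be a finite set of primes. Choose a local Campana point $\mathbf v_p$ for each $p\in\Sigma$, and a real point $\mathbf v_\infty$. We show that $\gg T^a$ Campana points of height at most $T$ lie in any given neighbourhood of these points. This gives both $c>0$ and the density statement.

We enlarge $\Sigma$ so that it contains the primes dividing $2Q_0\Delta_A$ and all primes up to a large bound depending on $R$. Small perturbations preserve the local Campana condition, so we may assume that none of the chosen points lies on the boundary. Scale $\mathbf v_\infty$ so that $|\ell_i(\mathbf v_\infty)|<1$ for all $i$.

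For each $i$ we construct $b_i\in\mathcal B_{m_i}$, with the sign of $\ell_i(\mathbf v_\infty)$, such that $\ell_i(\mathbf v_p)/b_i$ is an $m_i$-th power in $\Z_p$ for every $p\in\Sigma$. Let $k_{i,p}\in\{0,m_i+1,\dots,2m_i-1\}$ be congruent modulo $m_i$ to the valuation of $\ell_i(\mathbf v_p)$. By the Campana condition it does not exceed that valuation. Put
\begin{equation*}
b_i=\pm\varpi_i^{m_i+1}\prod_{p\in\Sigma}p^{k_{i,p}},
\end{equation*}
where the $\varpi_i\notin\Sigma$ are distinct primes. What remains is a condition on the class of $\varpi_i$ in $\Z_p^\times/(\Z_p^\times)^{m_i}$ for $p\in\Sigma$. It can be met by Dirichlet's theorem.

Apply Proposition \ref{count} with $\mathcal B_i'=\{b_i\}$, with $\mathcal J_i$ a small interval around $\ell_i(\mathbf v_\infty)$, and with $Q$ a high power of $\prod_{p\in\Sigma}p$. Let $\mathbf z^0$ be the class determined by the $\ell(\mathbf v_p)$. Every vector counted by $\mathsf N^*(T)$ comes from a Campana point in the given neighbourhood. So it suffices to show that $\mathfrak c^*>0$.

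Each $\nu_i$ is now a product of local measures. Up to a positive factor, $\mathfrak c_d$ is therefore the singular integral times the singular series of the system
\begin{equation}\label{system}
\sum_{i=1}^sb_ix_i^{m_i}\mathbf a_i=0
\end{equation}
with the imposed local conditions. By Proposition \ref{major} and the bound $\mathfrak c_d\ll d^{-3}$, the constant $\mathfrak c^*$ is a positive multiple of an absolutely convergent product of local densities. At $p\notin\Sigma$ the local condition is that some $b_ix_i^{m_i}$ be a unit. Each density is positive once there is a nonsingular local solution satisfying the local condition.

At the real place and at $p\in\Sigma$, the chosen points give solutions with all $x_i\neq0$. These are nonsingular by Proposition \ref{geom}(1).

For $p\notin\Sigma$, put $x_i=1$ for $i>\sigma$, and count the solutions of \eqref{system} with $x_1,\dots,x_\sigma\in\mathbb F_p^\times$ by additive characters. At most one $b_i$ is divisible by $p$. So for $0\neq\alpha\in\mathbb F_p^R$, at most $R$ of the coefficients $b_iL_i(\alpha)$ vanish. The bound for Gauss sums shows that the number of solutions is
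\begin{equation*}
(p-1)^\sigma p^{-R}+O_R\bigl(p^{(\sigma+R)/2}\bigr).
\end{equation*}
This is positive, since $\sigma>3R$ and $p$ is large. Such a solution is nonsingular modulo $p$, and it lifts by Hensel's lemma. Hence $\mathfrak c^*>0$. \qed

\subsection{Proof of Theorem \ref{main2}}
Let the primitive vector $\mathbf v\in\Z^{n+1}$ represent a Campana point off the boundary. Take $\Sigma$ as above and $\mathbf v_p=\mathbf v$ for all $p\in\Sigma$. When $m_i=\infty$, put $b_i=\ell_i(\mathbf v)=\pm1$ and $\mathcal J_i=[-1,1]$. These indices contribute constant terms to \eqref{system} at the finite places, and nothing at the real place.

More than $R$ of the multiplicities are finite. By Proposition \ref{geom}(1) there is therefore a real vector $\mathbf t\in(-1,1)^s\cap\ker A$ such that $t_i=0$ exactly when $m_i=\infty$. We use $\mathbf t$ in place of $\ell(\mathbf v_\infty)$, and choose $b_i$ and $\mathcal J_i$ for the finite $m_i$ as before. Then $\mathbf t$ gives a nonsingular real solution, and $\mathbf v$ gives a nonsingular solution at each $p\in\Sigma$. The count modulo $p\notin\Sigma$ is unaffected by constant terms. Hence $\mathfrak c^*>0$, and so $c>0$. \qed

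\end{document}
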